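# The Deligne–Langlands correspondence for "affine" Hecke algebras of Kac–Moody groups

Claude

*Autonomous unpublished manuscript*

In this paper we realise the "affine" Hecke algebra $\widehat H$ of an arbitrary Kac–Moody group $G$ as a convolution algebra, both globally and near a point $s$ of the maximal torus, and we use this to classify simple modules.

Garland and Grojnowski [GG, 4.5] showed, for symmetrisable $G$, that the equivariant $K$-group of the Steinberg variety $\Lambda$ is the regular representation of $\widehat H$. They also proposed a family of standard modules. Write $\mathcal O_s$ for the category of modules whose generalised weights lie in the Weyl group orbit of $s$. We prove the following, for every generalised Cartan matrix.

1. The $K$-group of $\Lambda$ is isomorphic to $\widehat H$ as a ring (Theorem 2.5).
2. Suppose $s$ has finite stabiliser in the Weyl group. Then, for every $q\in\mathbf C^*$, the category $\mathcal O_s$ is described by an Ext algebra of perverse sheaves, and these sheaves give the simple modules and their characters (Theorem 4.4).
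3. Suppose $q$ is not a root of unity and the centraliser of $s$ in $G$ is an algebraic group. Then the Deligne–Langlands classification holds in full. Every non-zero standard module has a unique simple quotient, each simple object of $\mathcal O_s$ arises from exactly one parameter, and the multiplicities are given by intersection cohomology (Theorem 6.3).
4. The classification is false without a hypothesis on $s$. Already in type $A_2^{(1)}$, the point $s=1$ carries one parameter and uncountably many simple modules (Proposition 7.1).

In finite type, (1)–(3) are due to Kazhdan–Lusztig and Ginzburg [KL, CG]. In untwisted affine type, the ring isomorphism and the classification by perverse sheaves are due to Vasserot and Varagnolo–Vasserot [V, VV1]; see [LY, Li] for the degenerate algebra. For symmetrisable $G$, a geometric realisation of $\widehat H$ also appears in the recent work of Davis, Losev and Morton-Ferguson [DLM]. So (1) is a modest extension, and the main results are (2)–(4). Beyond affine type, the closest work we know is that of Hébert [H1], who treats by algebraic methods the case of trivial stabiliser and certain cases in rank two.

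Many of the tools are borrowed. The product in §2 follows [VV1, BFN], and §§3–4 follow [L1, VV2, Sau]. In §6 we use arguments from [DLP, L2] and a purity argument of Kato [Kat]. The chief new ingredient is §5, which shows that the nilpotent elements that matter belong to $\mathfrak{sl}_2$-triples, although the Jacobson–Morozov theorem fails in a Kac–Moody algebra. We do not classify the simple modules when the stabiliser of $s$ is infinite.

## 1. Notation

Let $(a_{ij})_{i,j\in I}$ be a generalised Cartan matrix. Let $T$ be a complex torus with character lattice $X$, linearly independent simple roots $\alpha_i\in X$, and simple coroots satisfying $\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$. The coroots may be dependent, so Cherednik's algebra is included.

Let $\mathfrak g$ be the Kac–Moody algebra with Cartan subalgebra $\mathfrak t$, and $G\supset B\supset T$ the maximal Kac–Moody group [Ku, Ma]. Let $\Phi$ be the set of roots, $W$ the Weyl group, and $\mathfrak n=\prod_{\alpha>0}\mathfrak g_\alpha$. The ind-variety $\mathcal B=G/B$ is the union of the cells $\mathcal B_w=BwB/B$. Put $\operatorname{Inv}(w)=\Phi^+\cap w\Phi^-$, and fix $\rho^\vee\in\mathfrak t_{\mathbf Q}$ with $\alpha_i(\rho^\vee)=1$ for all $i$. "Almost all" means all but finitely many.

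Let $Q_+=\sum\mathbf N\alpha_i$. Call a non-zero $\gamma\in Q_+$ *antidominant* if $\langle\gamma,\alpha_i^\vee\rangle\le0$ for all $i$. We use the following standard facts [Kac, 3.12, 5.1–5.5, 5.12; Dy].

**(R1)** Roots have connected support. If $\beta$ is a real root, then $\beta$-strings are unbroken and $2\beta$ is not a root.

**(R2)** The positive imaginary roots are stable under $W$ and under multiplication by positive integers. An antidominant element with connected support is an imaginary root.

**(R3)** A $W$-orbit in $Q_+\setminus0$ contains a unique antidominant element $\gamma$. We have $w\gamma-\gamma\in Q_+$ for all $w$, and the stabiliser of $\gamma$ is generated by simple reflections.

**(R4)** A finite set of real roots which is stable under its own reflections generates a finite subgroup of $W$. If $W'\subset W$ is a finite subgroup, then $\nu_0=\sum_{u\in W'}u\rho^\vee$ is positive on almost all positive roots. Its eigenspaces in $\mathfrak g$ are finite dimensional, and its centraliser in $G$ is a reductive algebraic group.

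Put $R=\mathbf Z[q^{\pm1}][X]$. The algebra $\widehat H=\bigoplus_wRT_w$ is defined by the braid relations, $(T_i+1)(T_i-q)=0$, and
$$fT_i-T_i\,s_i(f)=(q-1)\frac{f-s_i(f)}{1-e^{-\alpha_i}},\qquad f\in R.\tag{1}$$
Put $c(\alpha)=(1-qe^{-\alpha})/(1-e^{-\alpha})$. We embed $\widehat H$ in $\operatorname{Frac}(R)\rtimes W$ by
$$T_i=q+c(\alpha_i)(s_i-1).\tag{2}$$
Each relation involves only a finite root system of rank at most two, where this formula is classical [L1]. The map is injective, also after specialising $q$, because
$$T_w=\prod_{\alpha\in\operatorname{Inv}(w)}c(\alpha)\cdot w+\text{terms lower in the Bruhat order}.\tag{3}$$

## 2. The algebra $K^{T\times\mathbf C^*}(\Lambda)$

**2.1.** We use the model of the Steinberg variety from [VV1], namely $\Lambda=\{(gB,x)\mid x\in\mathfrak n\cap g\mathfrak n\}$. The group $\mathbf C^*$ scales $x$, so that linear functions have character $q$.

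Let $F\subset W$ be a finite lower set for the Bruhat order, and $\mathcal B_F$ the corresponding projective variety. Let $\mathfrak n_k\subset\mathfrak n$ be the ideal of heights greater than $k$, and put $\mathfrak n^k=\mathfrak n/\mathfrak n_k$. For large $k$ we have $\mathfrak n_k\subset g\mathfrak n$ for all $gB\in\mathcal B_F$. The part of $\Lambda$ over $\mathcal B_F$ is then the preimage of a closed subvariety $\Lambda_F^k\subset\mathcal B_F\times\mathfrak n^k$. Define
$$K^{T\times\mathbf C^*}(\Lambda)=\varinjlim_F\varinjlim_kK^{T\times\mathbf C^*}(\Lambda^k_F),$$
using direct image in $F$ and inverse image in $k$. The latter maps are isomorphisms by homotopy invariance. Replacing $T$ by $B$ does not change these groups.

Derived restriction to $x=0$, followed by localisation to the fixed points of $\mathcal B_F$, gives an $R$-linear map
$$\zeta:K^{T\times\mathbf C^*}(\Lambda)\to\operatorname{Frac}(R)\rtimes W.$$
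Here the class of the point $wB$ is identified with $w$. Let $\xi_w$ be the class of the structure sheaf of the closure of the part of $\Lambda_F^k$ over $\mathcal B_w$.

**Lemma 2.2.** *The $\xi_w$ form an $R$-basis, and $\zeta(\xi_w)$ has the form (3). In particular $\zeta$ is injective.*

*Proof.* Over $\mathcal B_w$ the variety $\Lambda_F^k$ is a vector bundle, so the first assertion is the cellular fibration lemma [CG, 5.5]. At $wB$, the cotangent weights of $\mathcal B_w$ are the $e^{-\alpha}$ with $\alpha\in\operatorname{Inv}(w)$. The conormal weights of the fibre in $\mathfrak n^k$ are the $qe^{-\alpha}$ for the same $\alpha$. So the coefficient of $w$ is $\prod c(\alpha)$. ∎

**2.3.** We now define the product. Let $\mathcal A$ and $\mathcal A'$ be $B\times\mathbf C^*$-equivariant coherent sheaves on $\Lambda_F^k$ and $\Lambda^l_{F'}$, with $k$ large compared with $l$, $F$ and $F'$. Choose a finite dimensional quotient $\bar B$ of $B$ acting on $\mathcal B_{F'}\times\mathfrak n^l$ and on $\mathcal A'$. Let $\widetilde\Lambda\to\Lambda^k_F$ be the $\bar B$-torsor induced by $G\to\mathcal B$.

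The rule $(g,x)\mapsto g^{-1}x$ defines a morphism $\widetilde\Lambda\to\mathfrak n^l$. On $\widetilde\Lambda\times\mathcal B_{F'}\times\mathfrak n^l$, with coordinates $(g,x,g'B,x')$, tensor $\mathcal A\boxtimes\mathcal A'$ with the Koszul complex of the equation $g^{-1}x=x'$. The cohomology sheaves are coherent, and are supported where $x'=g^{-1}x$ and $x\in gg'\mathfrak n$. Descend them along $\bar B$, and take the derived direct image under $(g,x,g'B)\mapsto(gg'B,x)$, which is proper on their support. The alternating sum is a class $[\mathcal A]*[\mathcal A']\in K^{T\times\mathbf C^*}(\Lambda)$.

**Lemma 2.4.** *We have $\zeta([\mathcal A]*[\mathcal A'])=\zeta[\mathcal A]\,\zeta[\mathcal A']$. Hence $*$ is well defined and associative.*

*Proof.* Restriction to $x=0$ is tensor product with a Koszul complex on $\mathfrak n^k$, so it commutes with each step of 2.3. We may therefore replace $\mathcal A$ by its derived restriction to $x=0$, whose cohomology sheaves live on $\mathcal B_F\times0$. On this locus the map to $\mathfrak n^l$ is zero. The construction thus becomes the ordinary convolution on $G/B$ with the derived restriction of $\mathcal A'$ to $x'=0$.

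Ordinary convolution needs only $T\times\mathbf C^*$-equivariance of its first argument, and is $R$-linear in it. Convolution with the point $wB$ is translation by $w$. So after localisation it is the product of $\operatorname{Frac}(R)\rtimes W$. The last assertion follows since $\zeta$ is injective. ∎

**Theorem 2.5.** *The map $\zeta$ is a ring isomorphism from $K^{T\times\mathbf C^*}(\Lambda)$ onto $\widehat H$. It sends $\xi_{s_i}+(q-1+qe^{-\alpha_i})\xi_1$ to $T_i$.*

*Proof.* We have $\zeta(\xi_1)=1$. The class $\xi_{s_i}$ is that of the product of a projective line with the hyperplane $(\mathfrak n\cap s_i\mathfrak n)/\mathfrak n_k$. Hence
$$\zeta(\xi_{s_i})=(1-qe^{-\alpha_i})\Big(\frac1{1-e^{\alpha_i}}+\frac1{1-e^{-\alpha_i}}s_i\Big)=T_i-q+1-qe^{-\alpha_i}.$$
By Lemma 2.4, the image of $\zeta$ therefore contains $\widehat H$. By (3) and Lemma 2.2, the matrix expressing the $T_w$ in terms of the $\zeta(\xi_w)$ is unitriangular. So the image is $\widehat H$. ∎

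## 3. Localisation at $s$

**3.1.** From now on $q\in\mathbf C^*$, and $\widehat H$ is the specialised algebra over $\mathbf C$. Fix $s\in T$, with stabiliser $W_s\subset W$. A module $M$ lies in $\mathcal O_s$ if $M=\bigoplus_{t\in Ws}M_t$, where $M_t$ consists of the vectors killed by a power of the maximal ideal of $t$ in $\mathbf C[X]$. By (1), every simple module on which $\mathbf C[X]$ acts locally finitely lies in some $\mathcal O_s$.

Let $S=\operatorname{Sym}\mathfrak t^*$, and let $\widehat S$ be its completion at the origin. Put
$$\mathbf S=\prod_{t\in Ws}\widehat Se_t,\qquad\mathbf F=\prod_{t\in Ws}\operatorname{Frac}(\widehat S)e_t,$$
where the $e_t$ are orthogonal idempotents. The group $W$ acts by $y(fe_t)=y(f)e_{yt}$. The map $e^\lambda\mapsto\sum_t\lambda(t)\exp(\lambda)e_t$ embeds $\mathbf C[X]$ equivariantly in $\mathbf S$, with dense image.

If $\alpha_i(t)=1$ then $s_it=t$. It follows that the right side of (1) defines a continuous operator on $\mathbf S$. Thus $\mathbf H=\bigoplus_y\mathbf ST_y$ is a subring of $\mathbf F\rtimes W$. By continuity, $\mathcal O_s$ is the category of $\mathbf H$-modules $M=\bigoplus e_tM$ on which $\mathfrak t^*$ acts locally nilpotently.

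**3.2.** For a real root $\alpha$, let $a_t(\alpha)$ be $1$ if $\alpha(t)=q$, and $0$ otherwise. Let $b_t(\alpha)$ be $1$ if $\alpha(t)=1$, and $0$ otherwise. Choose a $W_s$-invariant function $m$ from the real roots to $\{0,1\}$ such that
$$m(\alpha)+m(-\alpha)=a_s(\alpha)+a_s(-\alpha).\tag{4}$$
For example one may take $m=a_s$. For $t=w^{-1}s$ put $m_t(\alpha)=m(w\alpha)$. Define $\tau_i\in\mathbf F\rtimes W$ by
$$e_t\tau_i=\begin{cases}\alpha_i^{m_t(\alpha_i)}\,e_ts_i&\text{if }\alpha_i(t)\ne1,\\ \alpha_i^{m_t(\alpha_i)-1}\,e_t(s_i-1)&\text{if }\alpha_i(t)=1.\end{cases}$$
Let $\tau_y$ be the product of the $\tau_i$ along a chosen reduced word for $y$. Then $e_t\tau_y=e_t\tau_ye_{y^{-1}t}$, and
$$e_t\tau_y=\prod_{\alpha\in\operatorname{Inv}(y)}\alpha^{m_t(\alpha)-b_t(\alpha)}\,e_ty+\text{lower terms}.\tag{5}$$

**Lemma 3.3.** *There is an automorphism of $\mathbf F\rtimes W$, trivial on $\mathbf F$, which carries $\mathbf H$ onto $\bigoplus_y\mathbf S\tau_y$.*

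*Proof.* The function $m_t-a_t$ is odd by (4), and it vanishes on the roots with $\alpha(t)=1$. Let $f(\alpha)\in\mathbf F^\times$ have $t$-component $\alpha$, $1$ or $(-\alpha)^{-1}$, according as $m_t(\alpha)-a_t(\alpha)$ is $1$, $0$ or $-1$. Then $f(-\alpha)=f(\alpha)^{-1}$ and $y(f(\alpha))=f(y\alpha)$.

The set $\operatorname{Inv}(yy')$ is obtained from $\operatorname{Inv}(y)\cup y\operatorname{Inv}(y')$ by cancelling opposite pairs. Hence $y\mapsto\prod_{\alpha\in\operatorname{Inv}(y)}f(\alpha)\cdot y$ defines an automorphism.

The $t$-component of $c(\alpha)$ is a unit times $\alpha^{a_t(\alpha)-b_t(\alpha)}$. So by (2) the automorphism sends $T_i$ into $\mathbf S^\times\tau_i+\mathbf S$. The lemma follows by induction on length. ∎

We identify $\mathbf H$ with its image. Then $e_t\mathbf He_{t'}$ is the free $\widehat S$-module on the $e_t\tau_y$ with $yt'=t$.

## 4. Simple modules

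**4.1.** In this section $W_s$ is finite. Take $\nu_0$ as in (R4) for $W'=W_s$, and let $L$ be the centraliser of $s$ in $Z_G(\nu_0)$. This is a reductive group, possibly disconnected. Its roots are the real roots with $\alpha(s)=1$, and $N_L(T)/T=W_s$.

Let $B_w$ be the Borel subgroup of $L^\circ$ whose roots lie in $w\Phi^+$. Taking fixed points in each cell of $\mathcal B$, we find
$$\mathcal B^s=\bigsqcup_{t\in Ws}\mathcal B(t),\qquad\mathcal B(t)=LwB/B\simeq L/B_w\quad\text{for }t=w^{-1}s.$$

Call an $L$-submodule $V\subset\mathfrak g$ *admissible* if $m(\alpha)=\dim(V\cap\mathfrak g_\alpha)$ satisfies (4). The $q$-eigenspace $\mathfrak g_q$ of $s$ is admissible. Fix an admissible $V$, put $V_w=V\cap w\mathfrak n$, and let
$$\pi_t:\widetilde V_t=\{(gB,v)\in\mathcal B(t)\times V\mid v\in g\mathfrak n\}=L\times^{B_w}V_w\longrightarrow V$$
be the projection.

**4.2.** As $V$ may be infinite dimensional, we truncate it. Let $V(n)$ be the eigenspaces of $\nu_0$, and put $V^k=\bigoplus_{|n|\le k}V(n)$. Define a functor of equivariant derived categories $D_L(V^k)\to D_L(V^{k+1})$ by external product with the constant perverse sheaf on $V(k+1)$ and the skyscraper at $0\in V(-k-1)$. It is fully faithful and preserves simple perverse sheaves. Let $D_L(V)$ be the direct limit.

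For fixed $w$ and large $n$ we have $V(n)\subset V_w$ and $V(-n)\cap V_w=0$. So the direct images of the constant perverse sheaves on the truncations of $\widetilde V_t$ define an object $\mathcal P_t\in D_L(V)$. Any computation with finitely many $t$ takes place in a single $V^k$, and we omit $k$ from the notation.

By the decomposition theorem [BL],
$$\mathcal P_t=\bigoplus_{\mathcal L\in\mathfrak L}M(\mathcal L)_t\otimes\mathcal L.$$
Here the $M(\mathcal L)_t$ are finite dimensional graded vector spaces, and $\mathfrak L$ is the set of simple perverse sheaves which occur for some $t$. Put
$$\mathcal E=\bigoplus_{t,t'}\operatorname{Ext}_L^*(\mathcal P_{t'},\mathcal P_t).$$
This algebra acts on $\bigoplus_tH^*_L(\widetilde V_t)=\bigoplus_tSe_t$. Here $\lambda\in X$ stands for the Chern class of the corresponding line bundle on $G/B$.

**Lemma 4.3.** *This action is faithful, and it identifies $e_t\mathcal Ee_{t'}$ with $\bigoplus_{yt'=t}Se_t\tau_y$.*

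*Proof.* Write $t=w^{-1}s$. By the equivariant form of [CG, 8.6], the algebra $\mathcal E$ is the convolution algebra with
$$e_t\mathcal Ee_{t'}=H_*^L(\widetilde V_t\times_V\widetilde V_{t'})=H_*^T(Z),\qquad Z=\{(gB,v)\in\mathcal B(t')\times V_w\mid v\in g\mathfrak n\}.$$
Homology here is Borel–Moore homology. The $T$-fixed points of $\mathcal B(t')$ are the $wyB$ with $yt'=t$. Over the $B_w$-orbit of $wyB$, the variety $Z$ is a vector bundle $Z_y$ with fibre $V_w\cap V_{wy}$. So the classes $[\bar Z_y]$ form an $S$-basis.

By localisation on $\mathcal B(t')$, the class $[\bar Z_y]$ acts as $\sum_{y'}c_{y,y'}e_ty'$ with $c_{y,y'}\in\operatorname{Frac}S$. The coefficient vanishes unless $wy'B$ lies in the closure of the orbit of $wyB$.

The weights of $V_w/(V_w\cap V_{wy})$ are the $w\alpha$ for $\alpha\in\operatorname{Inv}(y)$, with multiplicities $m_t(\alpha)$. The tangent weights of the orbit are the same $w\alpha$, with multiplicities $b_t(\alpha)$. Hence $c_{y,y}$ is the leading coefficient in (5). Distinct elements of $W$ are linearly independent as operators on $S$, so the action is faithful.

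Take $y=s_i$. If $\alpha_i(t)\neq1$, the orbit is a point. If $\alpha_i(t)=1$, its closure is a projective line, and $\bar Z_y$ is the product of this line with $V_w\cap V_{ws_i}$. In both cases $[\bar Z_y]$ acts as $e_t\tau_i$.

Therefore $\bigoplus Se_t\tau_y\subset e_t\mathcal Ee_{t'}$. Both are free $S$-modules of rank $|W_s|$. Their bases are triangular with respect to the $e_ty$, possibly for different orders, and have the same diagonal entries. So the inclusion has determinant $1$ and is an equality. ∎

Call an $\mathcal E$-module $M=\bigoplus e_tM$ *nilpotent* if $\mathfrak t^*$ acts locally nilpotently on it.

**Theorem 4.4.** *Let $q\in\mathbf C^*$ be arbitrary, and suppose that $W_s$ is finite.*

(a) *The category $\mathcal O_s$ is equivalent to the category of nilpotent $\mathcal E$-modules.*

(b) *The simple objects of $\mathcal O_s$ are the $M(\mathcal L)=\bigoplus_tM(\mathcal L)_t$ for $\mathcal L\in\mathfrak L$, and these are pairwise non-isomorphic. The dimension of the generalised weight space at $t$ is the total multiplicity of the shifts of $\mathcal L$ in $\mathcal P_t$.*

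*Proof.* The ring $H_L^*(\mathrm{pt})$ acts centrally on $\mathcal E$, and each $Se_t$ is finite over it. By Lemmas 3.3 and 4.3, the module $e_t\mathbf He_{t'}$ is the completion of $e_t\mathcal Ee_{t'}$ at the ideal $H_L^{>0}(\mathrm{pt})$. With 3.1, this gives (a).

The groups $\operatorname{Ext}_L^{>0}(\mathcal L',\mathcal L)$ span an ideal $\mathcal R\subset\mathcal E$. The quotient is
$$\mathcal E/\mathcal R=\bigoplus_{\mathcal L}\bigoplus_{t,t'}\operatorname{Hom}(M(\mathcal L)_{t'},M(\mathcal L)_t).$$
Its simple modules are the $M(\mathcal L)$. They are nilpotent, since $\mathfrak t^*$ raises degrees.

Conversely, let $M$ be simple and nilpotent. Then $H_L^{>0}(\mathrm{pt})$ kills $M$. Let $e$ be a finite sum of the $e_t$. The algebra $e\mathcal Ee/H_L^{>0}(\mathrm{pt})e\mathcal Ee$ is finite dimensional, and the image of $e\mathcal Re$ in it is nilpotent. The module $eM$ is simple or zero, so $e\mathcal Re$ kills it. Hence $\mathcal RM=0$. ∎

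## 5. Nilpotent orbits

**5.1.** In §§5–6, $q$ is not a root of unity and the centraliser of $s$ is an algebraic group. By this we mean that $W_s$ is finite and $\dim\mathfrak g^s<\infty$. Then no imaginary root is trivial on $s$, and the Bruhat decomposition gives $Z_G(s)=L$. We write $\mathfrak l=\mathfrak g^s$.

The hypothesis holds, for example, when $\log|s|$ is in the interior of the Tits cone. In affine type it says that $\delta(s)$ is not a root of unity.

Put
$$\Psi=\{\alpha\in\Phi\mid\alpha(s)\in q^{\mathbf Z}\},\qquad\mathfrak a=\mathfrak t\oplus\bigoplus_{\alpha\in\Psi}\mathfrak g_\alpha.$$

**Lemma 5.2.** *There is an element $h\in\mathfrak t_{\mathbf Q}$, fixed by $W_s$, with the following properties.*

(i) *For every $\alpha\in\Psi$ we have $\alpha(s)=q^{\pm\alpha(h)}$, with $\alpha(h)\in\mathbf Z$.*

(ii) *We have $\alpha(h)<0$ for almost all $\alpha\in\Psi^+$.*

*If no positive imaginary root takes a value $q^n$ with $n>0$ at $s$, then all signs in (i) can be taken to be $+$.*

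*Proof. Step 1.* Let $\Psi'$ be the set of roots of $\Psi$ supported in some subdiagram. We show that if all roots of $\Psi'$ are real, then $\Psi'$ is finite.

Suppose $\Psi'$ contained a string $\alpha-2\beta,\dots,\alpha+2\beta$ with $\beta\in\Psi'$. By (R1), neither $(\alpha\pm2\beta)-\alpha$ nor $(\alpha\pm2\beta)+\alpha$ is a root. So $\langle\alpha\pm2\beta,\alpha^\vee\rangle=0$, and adding these gives $4=0$. Thus $|\langle\alpha,\beta^\vee\rangle|\le3$ for all $\alpha,\beta\in\Psi'$.

Suppose distinct $\alpha,\beta\in\Psi'$ had the same pairing with every coroot of $\Psi'$. Then $\langle\alpha,\beta^\vee\rangle=2$, so $\alpha-\beta\in\Psi'$, and this root would pair to zero with its own coroot. So a root of $\Psi'$ is determined by finitely many bounded integers, and $\Psi'$ is finite.

*Step 2.* Let $C$ be the set of non-empty sums of positive imaginary roots from $\Psi$. It is stable under $W_s$, and under $s_\beta$ for real $\beta\in\Psi$. If $C$ is empty, put $J=\emptyset$.

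Otherwise choose $\gamma\in C$ whose antidominant conjugate has support of the largest size. The lemma is unaffected by conjugating $s$ by $W$, so we may assume that $\gamma$ is antidominant. Let $J$ be its support, with connected components $J_1,\dots,J_r$. In either case let $J^\perp$ be the set of vertices neither in $J$ nor joined to it.

We claim that if $w\gamma$ is supported in $J$, then $w\in W_{J\cup J^\perp}$. Choose $u\in W_J$ so that $uw\gamma$ has minimal height. Then $uw\gamma$ is antidominant, so it equals $\gamma$. The simple reflections fixing $\gamma$ lie in $J\cup J^\perp$, and the claim follows from (R3).

Now let $\gamma'\in C$, and choose $w$ with $w(\gamma+\gamma')$ antidominant. Its support contains that of $w\gamma$, hence contains $J$, hence equals $J$ by maximality. By the claim $w\in W_{J\cup J^\perp}$, so $\gamma'$ is supported in $J$.

Applying this to the images of $\gamma$, we see that $W_s$ and the $s_\beta$ lie in $W_{J\cup J^\perp}$. So $\Psi$ is the disjoint union of $W_s$-stable sets $\Psi_1,\dots,\Psi_r,\Psi_\perp$, supported in $J_1,\dots,J_r,J^\perp$ respectively. The set $\Psi_\perp$ contains no imaginary root, so it is finite by Step 1.

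*Step 3.* The component $\gamma_j$ of $\gamma$ on $J_j$ is a sum of roots from $\Psi$, and is antidominant with connected support. So it is an imaginary root in $\Psi_j$, and $\gamma_j(s)\ne1$.

Define an additive function $d$ on the lattice spanned by $\Psi$ as follows. On $\Psi_\perp$ put $d(\alpha)=\log_q\alpha(s)$. On $\Psi_j$ put $d(\alpha)=\pm\log_q\alpha(s)$, with the sign chosen so that $d(\gamma_j)<0$. Then $d$ is $W_s$-invariant, so it is given by a $W_s$-fixed $h\in\mathfrak t_{\mathbf Q}$. This proves (i) and the last assertion.

Let $\gamma'\in\Psi_j$ be a positive imaginary root. We know that $d(\gamma')\neq0$. If $d(\gamma')>0$, consider $d(\gamma')\gamma_j-d(\gamma_j)\gamma'$, which is trivial on $s$. Its antidominant conjugate under $W_{J_j}$ has support $J_j$, by (R3). So it is an imaginary root, contrary to 5.1. Hence $d(\gamma')<0$.

Next let $\alpha\in\Psi_j$ be real and positive, with $d(\alpha)>0$. Applying the previous paragraph to $s_\alpha\gamma_j=\gamma_j+|\langle\gamma_j,\alpha^\vee\rangle|\alpha$, we get
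$$|\langle\gamma_j,\alpha^\vee\rangle|<|d(\gamma_j)|.$$
Let $J'=\{i\in J_j\mid\langle\gamma_j,\alpha_i^\vee\rangle=0\}$. There are two cases.

- Suppose $J'\neq J_j$. Then $J'$ is of finite type, by [Kac, 4.3] applied to the restriction of $\gamma_j$ to each component of $J'$. The inequality bounds the coefficients of $\alpha^\vee$ outside $J'$. By (R4) for the transposed matrix, there are only finitely many such $\alpha$.
- Suppose $J'=J_j$. Then $J_j$ is affine, and its roots fall into finitely many classes modulo $\mathbf Z\gamma_j$. Since $d(\gamma_j)<0$, there are again only finitely many such $\alpha$.

Finally, only finitely many roots have $d(\alpha)=0$. This proves (ii). ∎

**5.3.** Fix such an $h$. It defines an $L$-stable grading $\mathfrak a=\bigoplus\mathfrak a_n$ with $\mathfrak a_0=\mathfrak l$. From now on we take
$$V=\mathfrak a_1.$$
This is admissible by 5.2(i), and it equals $\mathfrak g_q$ when all signs are $+$. The signs generalise the two cases which are exchanged by Fourier transform in [V].

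Let $\mathcal T$ be the set of $\nu\in\mathfrak t_{\mathbf Q}$ which are positive on almost all of $\Psi^+$. It is a convex cone, stable under $s_\beta$ for real $\beta\in\Psi$. It contains $-h$ and every $w\rho^\vee$.

For a $T$-module $E$ we write $E^\nu$, $E_{\nu>0}$ and $E_{\nu\ge0}$ for the sums of the eigenspaces of $\nu$ with zero, positive and non-negative eigenvalues.

Let $\nu\in\mathcal T$. By 5.2(ii), the space $V_{\nu\ge0}$ is finite dimensional. In particular each $V_w$ is. By (R2), $\nu$ is positive on every imaginary root in $\Psi^+$. So by (R4), $\mathfrak a^\nu$ is a finite dimensional reductive Lie algebra acting locally finitely on $\mathfrak a$.

**Lemma 5.4.** *Let $\eta\in\mathcal T$ and $w\in W$. There is $w'\in W$ such that $\Psi\cap w'\Phi^+$ consists of the $\alpha\in\Psi$ with $\alpha(\eta)>0$, together with the $\alpha\in\Psi\cap w\Phi^+$ with $\alpha(\eta)=0$.*

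*Proof.* For small $\epsilon>0$, the set described is the set of roots of $\Psi$ positive on $\mu=\eta+\epsilon w\rho^\vee\in\mathcal T$. Let $n(\mu)$ be the number of roots in $\Psi^+$ negative on $\mu$, and suppose $\beta$ is one of them. It is a real root.

The $\alpha\in\Psi^+$ with $s_\beta\alpha>0$ contribute equally to $n(\mu)$ and to $n(s_\beta\mu)$. If $s_\beta\alpha<0$, then $\alpha-s_\beta\alpha$ is a positive multiple of $\beta$, so $\alpha(\mu)<\alpha(s_\beta\mu)$. The root $\beta$ contributes only to $n(\mu)$. Hence $n(s_\beta\mu)<n(\mu)$.

By induction there is a product $w'$ of reflections in $\Psi$ with $n(w'^{-1}\mu)=0$. This $w'$ has the required property. ∎

**5.5.** Say that $x\in V$ is *adapted to* $\eta\in\mathcal T$ if it belongs to an $\mathfrak{sl}_2$-triple $(x,\kappa,x^-)$ in $\mathfrak a^\eta$, with $\kappa=2(h+\eta)$ and $x^-\in\mathfrak a_{-1}$. The zero triple is allowed.

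In this situation put $V^-=V\cap\ker\operatorname{ad}x^-$. The representation theory of $\mathfrak{sl}_2$ gives
$$V=[\mathfrak l,x]\oplus V^-,\qquad\eta\le-1\text{ on }V^-.\tag{6}$$
In particular $[\mathfrak l^\eta,x]=V^\eta$ and $[\mathfrak l_{\eta\ge0},x]=V_{\eta\ge0}$.

**Proposition 5.6.** *Every element of $LV_w$ is $L$-conjugate to an adapted element, and $LV_w$ is a finite union of $L$-orbits.*

*Proof.* First let $\nu\in\mathcal T$ and $x_0\in V^\nu$. The graded Jacobson–Morozov theorem in $\mathfrak a^\nu$ gives a triple $(x_0,\kappa,x^-)$ of degrees $1,0,-1$. Conjugating by $(L^\nu)^\circ$, we may assume that $\kappa\in\mathfrak t_{\mathbf Q}$.

Then $\eta=\kappa/2-h$ commutes with the triple. So $\kappa$ lies in the derived algebra of $\mathfrak a^\nu\cap\mathfrak a^\eta$, while $\eta$ lies in its centre. Hence $\eta$ is the average of $-h$ over the Weyl group of this reductive algebra. By convexity $\eta\in\mathcal T$, so $x_0$ is adapted to $\eta$.

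Now fix an $L$-orbit meeting $V_w$. Consider the pairs $(x,\nu)$ with $x$ in the orbit, $\nu\in\mathcal T$ and $x\in V_{\nu\ge0}$. Such pairs exist, with $\nu=w\rho^\vee$. Choose one for which the component $x_0\in V^\nu$ of $x$ has $\dim Lx_0$ as large as possible. By the above we may assume that $x_0$ is adapted to some $\eta$, with its triple in $\mathfrak a^\nu$.

The decomposition (6) for $x_0$ is graded by both $\nu$ and $\eta$. Conjugating by $\exp(\mathfrak l_{\nu>0})$, one $\nu$-degree at a time, we may arrange that
$$x=x_0+z,\qquad z\in V^-\cap V_{\nu>0}.$$

Suppose $z\ne0$. On each joint eigencomponent of $z$, the weight of $\nu$ is positive and that of $\eta$ is negative. So there is a rational $c>0$ such that $\nu'=\nu+c\eta\in\mathcal T$ is non-negative on all these components and zero on at least one. Then $x\in V_{\nu'\ge0}$, and its component in $V^{\nu'}$ is $x_1=x_0+z_1$ with $0\ne z_1\in V^-\cap V_{\nu>0}$.

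The one-parameter subgroup given by $\nu$ moves $x_1$ along a non-constant curve in $x_0+V^-$ which tends to $x_0$. By (6), the point $x_0$ is isolated in $Lx_0\cap(x_0+V^-)$. So $x_0$ lies in the closure of $Lx_1$ but not in $Lx_1$. This gives $\dim Lx_1>\dim Lx_0$, a contradiction. Hence $x=x_0$ is adapted.

Finally, $LV_w$ lies in some $V^k$. If $x\in V^k$ is adapted to $\eta$, then $V^\eta=[\mathfrak l^\eta,x]$ is a sum of real root spaces contained in $V^k$. There are finitely many such sums. The orbit $L^\eta x$ is dense in $V^\eta$, so this subspace determines $Lx$. ∎

## 6. Standard modules

**6.1.** For $x\in V$, let $A(x)$ be the component group of $Z_L(x)$, and put
$$\mathcal B^s_x=\{gB\in\mathcal B^s\mid x\in g\mathfrak n\}=\bigsqcup_t\pi_t^{-1}(x).$$
Let $i_x$ be the inclusion of $x$ in $V$. The homology of $\pi_t^{-1}(x)$ is $H^*(i_x^!\mathcal P_t)$. So $H_*(\mathcal B_x^s)$ is a nilpotent $\mathcal E$-module, hence an object of $\mathcal O_s$, and it carries a commuting action of $A(x)$.

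For an irreducible representation $\chi$ of $A(x)$, the *standard module* is
$$\Delta(x,\chi)=\operatorname{Hom}_{A(x)}(\chi,H_*(\mathcal B^s_x)).$$
Let $\mathrm{IC}(x,\chi)$ be the corresponding simple perverse sheaf on the closure of $Lx$. By Proposition 5.6, every $\mathcal L\in\mathfrak L$ has this form.

**Lemma 6.2.** *The Hodge structure on each $H_n(\pi_t^{-1}(x))$ is pure of weight $-n$. Moreover $\mathrm{IC}(x,\chi)\in\mathfrak L$ if and only if $\Delta(x,\chi)\neq0$.*

*Proof.* We may assume that $\mathcal B^s_x$ is non-empty, and hence that $x$ is adapted to some $\eta$. Put $U=\exp(\mathfrak l_{\eta>0})$ and $P=L^\eta U$. By 5.5, the map $P\to V_{\eta\ge0}$ given by $p\mapsto p^{-1}x$ is smooth.

Let $\mathfrak u$ be the centraliser of $x$ in $\mathfrak l_{\eta>0}$. For $g\in Z_L(x)$, the element $g\kappa-\kappa=[x,gx^--x^-]$ commutes with $x$ and lies in the image of $\operatorname{ad}x$. So it belongs to $\mathfrak u$. Since $\exp(\mathfrak u)\kappa=\kappa+\mathfrak u$ and $L$ fixes $h$, we get
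$$Z_L(x)=\exp(\mathfrak u)\,Z',\qquad Z'=Z_L(x)\cap L^\eta.$$
Thus $Z_L(x)\subset P$, and $Z'$ maps onto $A(x)$.

Stratify $\pi_t^{-1}(x)$ by the $P$-orbits $PwB/B\subset\mathcal B(t)$. The stratum attached to $w$ is
$$\{p\in P\mid p^{-1}x\in V_w\}/(P\cap B_w),$$
which is smooth by the first paragraph. The one-parameter subgroup given by $\eta$ contracts it onto the smooth projective variety
$$Y_w=\{g\in L^\eta\mid g^{-1}x\in V_w\}/(L^\eta\cap B_w).$$
By [BB], the stratum is an affine space bundle over each component of $Y_w$. All of this is $Z'$-equivariant. The long exact sequences of the stratification now prove purity. They also show that if $\Delta(x,\chi)\ne0$, then $\chi$ occurs in $H_*(Y_w)$ for some $w$.

For this $w$, take $w'$ as in Lemma 5.4, and put $t'=w'^{-1}s$. Then
$$B_{w'}=(L^\eta\cap B_w)U,\qquad V_{w'}=V_w^\eta\oplus V_{\eta>0}.$$
The orbit $Px$ is dense in $V_{\eta\ge0}$, so $\mathcal P_{t'}$ is supported on the closure of $Lx$.

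Since $Z_L(x)\subset P$, we have $\dim Lx=\dim L/P+\dim V_{\eta\ge0}$. So every $P$-orbit in $Lx\cap V_{\eta\ge0}$ is open in $V_{\eta\ge0}$, and therefore equals $Px$. It follows that $g^{-1}x\in V_{w'}$ forces $g\in Z_L(x)P=P$. Hence $\pi_{t'}^{-1}(x)=Y_w$.

Thus $\chi$ occurs in the costalk of $\mathcal P_{t'}$ at a point of the open orbit of its support. So a shift of $\mathrm{IC}(x,\chi)$ is a summand of $\mathcal P_{t'}$. The converse follows by taking costalks at $x$. ∎

**Theorem 6.3.** *Suppose that $q$ is not a root of unity and that the centraliser of $s$ is an algebraic group. Let $V$ be as in 5.3.*

(a) *Every non-zero standard module $\Delta(x,\chi)$ has a unique simple quotient $M(x,\chi)$.*

(b) *The map $(x,\chi)\mapsto M(x,\chi)$ is a bijection onto the set of simple objects of $\mathcal O_s$. Its source is the set of $Z_G(s)$-conjugacy classes of pairs in which $x\in V$ and $\chi$ is an irreducible representation of $A(x)$ occurring in $H_*(\mathcal B^s_x)$.*

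(c) *The module $\Delta(x,\chi)$ has a decreasing filtration with semisimple quotients, finite on each weight space, and*
$$[\Delta(x,\chi):M(x',\chi')]=\sum_n\dim\operatorname{Hom}_{A(x)}\big(\chi,H^n(i_x^!\,\mathrm{IC}(x',\chi'))\big).$$

*Proof.* Define $M(x,\chi)=M(\mathrm{IC}(x,\chi))$. Then (b) follows from Theorem 4.4 and Lemma 6.2.

We have
$$\Delta(x,\chi)=\bigoplus_{\mathcal L}M(\mathcal L)\otimes\operatorname{Hom}_{A(x)}(\chi,H^*(i_x^!\mathcal L)).$$
Filter this by the degree in $H^*(i_x^!\mathcal L)$. The steps are submodules, and the ideal $\mathcal R$ kills the successive quotients. This gives (c). In particular $M(x,\chi)$ occurs exactly once.

For (a), put $\mathcal L=\mathrm{IC}(x,\chi)$, and let $e\in\mathcal E$ be the projection onto one shifted copy of $\mathcal L$ in some $\mathcal P_t$. Then $\mathcal Ee=\bigoplus_t\operatorname{Ext}_L^*(\mathcal L,\mathcal P_t)$. Taking costalks at $x$ gives an $\mathcal E$-linear map $\mathcal Ee\to\Delta(x,\chi)$. We show that it is onto.

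Let $j$ and $i$ be the inclusions of $Lx$ and of its boundary. We use the weights of mixed Hodge modules [Sa], normalised so that $\mathcal L$ and $\mathcal P_t$ are pure of weight zero. There is an exact sequence
$$\operatorname{Ext}^n_L(\mathcal L,\mathcal P_t)\to\operatorname{Ext}^n_L(j^*\mathcal L,j^!\mathcal P_t)\to\operatorname{Ext}^{n+1}_L(i^*\mathcal L,i^!\mathcal P_t).$$
The middle terms form the $\chi$-multiplicity space in the $Z_L(x)^\circ$-equivariant homology of $\pi_t^{-1}(x)$. The cohomology of the classifying space is pure, and so is the homology of the fibre, by Lemma 6.2. Hence the spectral sequence for equivariant homology degenerates. So the middle term is pure of weight $n$, and the sum of the middle terms maps onto $\Delta(x,\chi)_t$.

The right-hand term has weights at least $n+1$, since $i^*$ does not raise weights and $i^!$ does not lower them. So the first arrow is onto, as required.

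Thus $\Delta(x,\chi)$ is generated by $e\Delta(x,\chi)$, which is one dimensional by (c). Every proper submodule is therefore killed by $e$, so there is a unique maximal submodule. The simple quotient is not killed by $e$, so it is $M(x,\chi)$. ∎

## 7. The case $s=1$

Let $s=1$ and $q\ne1$. Then $\mathfrak g_q=\mathfrak g_{q^{-1}}=0$, and $Z_G(s)=G$ is connected. There is exactly one Deligne–Langlands parameter, so Theorem 6.3 would predict exactly one simple module.

**Proposition 7.1.** *Suppose that $(a_{ij})$ is symmetric and that its diagram contains a cycle through at least three vertices. Then $\mathcal O_1$ has uncountably many simple objects, and the principal series module $M=\widehat H\otimes_{\mathbf C[X]}\mathbf C_1$ is reducible.*

*Proof.* By Lemma 3.3, $\mathbf H$ is the completed nil Hecke ring of [KK], generated by $\widehat S$ and the $\partial_i=\alpha_i^{-1}(1-s_i)$. The product $\partial_y\partial_{y'}$ is $\partial_{yy'}$ if the lengths add, and is zero otherwise. For $\lambda\in\mathfrak t^*$ put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. Then $\lambda\partial_i=\partial_is_i(\lambda)+\lambda_i$.

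The module $M=\mathbf H/\mathbf H\mathfrak t^*$ has basis $\partial_yv$, where $v$ is the class of $1$. We grade it by the length of $y$. The commutation rule gives
$$\lambda\,\partial_i\partial_jv=\lambda_i\partial_jv+(\lambda_j-a_{ij}\lambda_i)\partial_iv,\qquad\lambda\,[\partial_i,\partial_j]v=a_{ij}(\lambda_j\partial_j-\lambda_i\partial_i)v.$$
Label the cycle by $\mathbf Z/n$, and put
$$z=\sum_{i\in\mathbf Z/n}a_{i,i+1}^{-1}[\partial_i,\partial_{i+1}].$$
The sum $\lambda zv$ telescopes to zero. So right multiplication by $z$ is an endomorphism of $M$, of degree two. Its image is a non-zero proper submodule.

The word $1,2,\dots,n,1,2,\dots$ of length $2N$ admits no braid move and has no two equal adjacent letters. By Tits' solution of the word problem, it is the only reduced word for its product $y$. The coefficient of $\partial_y$ in $z^N$ is thus a product of numbers $a_{i,i+1}^{-1}$. Hence $z^Nv\ne0$ for all $N$.

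Let $c\in\mathbf C^*$. If $v=v'(z-c)$ for some $v'\in M$, then comparing degrees gives $v'=-\sum_Nc^{-N-1}z^Nv$. This is an infinite sum, which is impossible. So $M/M(z-c)$ is a non-zero cyclic module, and it has a simple quotient $M_c$.

The image of $v$ in $M_c$ is an eigenvector of $z$ with eigenvalue $c$. Each $M_c$ has countable dimension, so $z$ has only countably many eigenvalues on it. The $M_c$ therefore fall into uncountably many isomorphism classes. ∎

In type $A_{n-1}^{(1)}$, the element $z$ is, up to sign, the second power sum in the affine Fomin–Stanley algebra [La]. The proposition also shows that Kato's irreducibility criterion does not extend to all Kac–Moody groups in the form stated in the arXiv version of [H2], which would make $M$ simple.
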